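\documentclass[a4paper,12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cf}{\operatorname{cf}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Lipschitz functions on weak Asplund spaces]{On G\^ateaux differentiability of Lipschitz functions on weak Asplund spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every locally Lipschitz real function on a weak Asplund space, or on a closed subspace of such a space, is G\^ateaux differentiable at the points of a dense set, and that its derivatives satisfy the mean value inequality. The proof shows also that the dual of every weak Asplund space is weakly Stegall.
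\end{abstract}

\maketitle

\section{Introduction}

All Banach spaces in this paper are real, and dual spaces carry the weak$^*$ topology unless a norm is mentioned. A Banach space is weak Asplund if each continuous convex function on an open convex subset of it is G\^ateaux differentiable at the points of a dense $G_\delta$-set. We follow the terminology of \cite{F}, \cite{Ph} and \cite{Je}.

A celebrated theorem of Preiss \cite{P} says: {\it a locally Lipschitz real function on an Asplund space is Fr\'echet differentiable on a dense set, and a locally Lipschitz real function on a space with an equivalent G\^ateaux smooth norm is G\^ateaux differentiable on a dense set}.

In the first statement, generic differentiability of convex functions is all that is assumed. The second one needs a smooth norm. Spaces with such a norm are weak Asplund, by Preiss, Phelps and Namioka \cite{PPN}, but Haydon \cite{H} showed that the converse fails. This leaves the following question.

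\begin{problem}\label{pb}
Let $X$ be a weak Asplund space and let $f:X\to\mathbb R$ be Lipschitz. Must $f$ be G\^ateaux differentiable at some point?
\end{problem}

Fabian and Preiss \cite{FP} obtained a weaker property, generic intermediate differentiability, on subspaces of Asplund generated spaces. The difficulty with Problem \ref{pb} is that no structure is known to be shared by all weak Asplund spaces. Under additional axioms, their duals need not be fragmentable \cite{KMS}, and need not even belong to Stegall's class \cite{K2}.

We answer Problem \ref{pb} in the affirmative, in ZFC and in the following stronger form.

\begin{theorem}\label{main}
Let $X$ be a closed subspace of a weak Asplund space, let $U\subseteq X$ be open and let $f:U\to\mathbb R$ be locally Lipschitz. Then the set $D$ of points of G\^ateaux differentiability of $f$ is dense in $U$. Moreover, for every segment $[y_0,y_1]\subseteq U$,
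$$
f(y_1)-f(y_0)\le\sup_{x\in D}f'(x)(y_1-y_0).
$$
\end{theorem}

In particular, continuous convex functions on a closed subspace of a weak Asplund space are densely G\^ateaux differentiable. This special case is also asserted in a recent preprint of Shang \cite{Sh}, on which we do not rely.

The proof goes through a property of families of compact convex sets in $X^*$, which we call (S). In Section 2 we adapt the method of Preiss \cite{P}, in the variational form given to it by Lindenstrauss, Preiss and Ti\v ser \cite{LPT}, so that (S) takes the place of a smooth norm. In Section 3 we show that every closed subspace of a weak Asplund space has (S).

Property (S) is a convex version of the weak Stegall property, studied by Kalenda \cite{K1} and by Moors and Somasundaram \cite{MS1}, \cite{MS2}. In Section 4 we deduce that duals of weak Asplund spaces are weakly Stegall.

\section{Lipschitz functions on spaces with property (S)}

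We write $B_X$ for the closed unit ball of $X$ and $B(x,r)$ for open balls. For a compact set $C\subseteq X^*$ and $x\in X$, we put $\sigma_C(x)=\max_{\varphi\in C}\varphi(x)$, and $\osc(x,C)$ is the oscillation of $x$ on $C$.

A {\it system} in $X^*$ is a nonempty set $T$ with a transitive relation $<$, together with nonempty compact convex sets $C_t\subseteq B_{X^*}$, $t\in T$, such that, writing $\sigma_t$ for $\sigma_{C_t}$,
\begin{itemize}
\item[(S1)] $s<t$ implies $C_s\subseteq C_t$;
\item[(S2)] for all $t\in T$, $x\in X$ and $\eps>0$ there is $s<t$ such that $\varphi(x)>\sigma_t(x)-\eps$ for all $\varphi\in C_s$.
\end{itemize}
A {\it branch} is a sequence $t_0>t_1>\dots$, and its {\it kernel} is $\bigcap_nC_{t_n}$. We say that $X$ has {\it property} (S) if every system in $X^*$ has a branch with a one-point kernel.

We denote by $f'(x,u)$ the two-sided derivative of $f$ at $x$ in the direction $u$.

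\begin{theorem}\label{th:lip}
Let $X$ have property {\rm (S)} and let $f:X\to\mathbb R$ be $1$-Lipschitz. Suppose that $\|w_0\|<1/2$, that $f'(x_0,w_0)$ exists, and that $\eps_0>0$. Then $f$ is G\^ateaux differentiable at some $x\in B(x_0,\eps_0)$ with $f'(x,w_0)>f'(x_0,w_0)-\eps_0$.
\end{theorem}

The function $f$ is fixed for the rest of this section.

\subsection{A mean value estimate}

For a finite-dimensional subspace $E\subseteq X$, let $D_E$ be the set of those $x$ for which the restriction of $f$ to $x+E$ is differentiable at $x$. By Rademacher's theorem, $D_E$ has full measure in every translate of $E$. Let
$$
I(x;u,a,r)=\sup_{0<|\tau|\le r}\Big|\frac{f(x+\tau u)-f(x)}{\tau}-a\Big|.
$$
This quantity is at most $\|u\|+|a|$ and is lower semicontinuous in $x$. It changes by at most $\|u-u'\|+|a-a'|$ when $(u,a)$ is replaced by $(u',a')$.

Let $\mathcal M$ be the uncentered Hardy--Littlewood maximal operator on the line. Fix $A\ge1$ with $\int(\mathcal Mg)^2\le A\int g^2$ for all $g\in L^2(\mathbb R)$, and put $K=32A$. The next lemma is a variant of the mean value estimate in \cite{P}.

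\begin{lemma}\label{mv}
Let $u,z\in B_X$ and $|\beta|\le1$. Assume that $a=f'(x,u)$ exists and that
$$
\theta=\limsup_{t\to0+}\Big|\frac{f(x+tz)-f(x)}t-\beta\Big|>0 .
$$
Then for every $\eps>0$ and every finite-dimensional $E\ni u,z$ there are $x'\in D_E\cap B(x,\eps)$, $\iota\in\{-1,1\}$ and $M\ge0$ such that
\begin{gather}
f'(x',u+\iota z)-\iota\beta-2M^2/K\ge a+\theta/8-\eps,\label{mv1}\\
I(x';u,a,r)\le I(x;u,a,r)+M+\|z\|+|\beta|+\eps\quad\text{for all }r>0.\label{mv2}
\end{gather}
\end{lemma}

\begin{proof}
Let $\ell\to0+$ along a sequence realizing the upper limit $\theta$. For each $\ell$, Fubini's theorem gives $e\in E$ with $\|e\|\le\ell^2$ such that the point
$$
\gamma(s)=x+e+su+(\ell-|s|)_+z
$$
lies in $D_E$ for almost all $s$. Put $\bar a=(f(\gamma(\ell))-f(\gamma(-\ell)))/2\ell$ and write
\begin{equation}\label{dec}
f(\gamma(s))=f(\gamma(-\ell))+\bar a(s+\ell)+\beta(\ell-|s|)_++h(s)+q(s),
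\end{equation}
where $h$ vanishes outside $(-\ell,\ell)$ and $q$ vanishes on $[-\ell,\ell]$. The function $h$ is $4$-Lipschitz. Since $f'(x,u)=a$, we have $\bar a\to a$ and $|h(0)|/\ell\to\theta$. For the same reason, with $R=4/\eps$, we have $q(s)=o(\ell)$ uniformly for $|s|\le(R+1)\ell$.

As $\int h'=0$, we get $\int(\mathcal Mh')^2\le4A\int|h'|=8A\int(h')_+$. Hence the function $k=(h')_+-2(\mathcal Mh')^2/K$ satisfies, for small $\ell$,
$$
\int_{-\ell}^{\ell}k\ge\frac12\int(h')_+\ge\frac{|h(0)|}2>\frac{3\theta\ell}8 .
$$
Since $k\le4$, the set $\{(1-\theta/64)\ell<|s|\le\ell\}$ contributes at most $\theta\ell/8$ to this integral. So there is $\xi\ne0$ with $|\xi|\le(1-\theta/64)\ell$, $\gamma(\xi)\in D_E$ and $k(\xi)>\theta/8$. In particular $h'(\xi)>0$.

Put $x'=\gamma(\xi)$, $M=\mathcal Mh'(\xi)$ and $\iota=-\operatorname{sign}\xi$. Then $\|x'-x\|\le2\ell$, and differentiation of \eqref{dec} at $\xi$ gives \eqref{mv1} for small $\ell$.

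If $|\tau|>R\ell$, the difference quotients of $f$ at $x$ and at $x'$ with increment $\tau u$ differ by at most $4/R=\eps$. If $|\tau|\le R\ell$, we use \eqref{dec} and the inequality $\|\gamma(\xi+\tau)-x'-\tau u\|\le|\tau|\|z\|$ to get
$$
|f(x'+\tau u)-f(x')-\bar a\tau|\le(M+\|z\|+|\beta|)|\tau|+|q(\xi+\tau)|.
$$
The last term is $o(\ell)$, and it vanishes unless $|\tau|\ge\theta\ell/64$. This gives \eqref{mv2} for small $\ell$.
\end{proof}

\subsection{Cells}

Let $\Phi(t)=(t_+)^2/K$. This function is nondecreasing, and it is $1$-Lipschitz on $(-\infty,2]$. Consider tuples $p=(x_p,u_p,a_p,c_p,r_p,s_p,\rho_p)$ with $x_p,u_p\in X$ and
$$
|a_p|\le1,\qquad c_p\ge0,\qquad r_p>0,\qquad 0<\rho_p\le s_p\le1-\|u_p\|.
$$
We put $B_p=B(x_p,\rho_p)$, $v_p=a_p-c_p$, and
$$
I_p(x)=I(x;u_p,a_p,r_p),\qquad P_p(x)=c_p+\Phi(I_p(x)-s_p),
$$
$$
G_p(w)=\inf_{E\ni w}\ \sup\{f'(x,w)-P_p(x):x\in B_p\cap D_E\}.
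$$
For a fixed $E$, the supremum is a convex $1$-Lipschitz function of $w\in E$, and it decreases as $E$ grows. Hence $G_p$ is convex and $1$-Lipschitz on $X$, and the set
$$
W_p=\{w\in X:\|w-u_p\|+|G_p(w)-v_p|<s_p\}
$$
is open.

Suppose that $x\in B_p$ and that $u,z,\beta,a,\theta$ are as in Lemma \ref{mv}. Put $d=\|u-u_p\|+|a-a_p|$ and $b=I_p(x)+2d+\|z\|+|\beta|$. By \eqref{mv2}, $I_p(x')\le M+b+\eps$, so $P_p(x')\le c_p+2M^2/K+(b+\eps)^2$. Letting $E$ grow and $\eps\to0$ in \eqref{mv1}, we obtain
\begin{equation}\label{low}
\max_{\iota=\pm1}\big(G_p(u+\iota z)-\iota\beta\big)\ge a-c_p+\theta/8-\big(I_p(x)+2d+\|z\|+|\beta|\big)^2 .
\end{equation}
In particular, taking $z=0$ and letting $\beta\to0+$, we see that
\begin{equation}\label{low0}
G_p(u_p)\ge v_p-I_p(x_p)^2\quad\text{whenever }f'(x_p,u_p)=a_p .
\end{equation}

We call $p$ a {\it cell} if $I_p(x_p)\le s_p$ and $u_p\in W_p$. For cells $p,q$ we write $q\prec p$ if $\overline{B_q}\subseteq B_p$, $P_q\ge P_p$ on $B_q$, and
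\begin{equation}\label{nest}
\|u_q-u_p\|+|v_q-v_p|+s_q\le s_p .
\end{equation}
This relation is transitive. It implies $G_q\le G_p$ and $c_p\le P_p(x_q)\le P_q(x_q)=c_q$.

\begin{lemma}\label{ref}
If $p$ is a cell, $w\in W_p$ and $\eta>0$, then there is a cell $q\prec p$ with $u_q=w$ and $s_q+|v_q-G_p(w)|<\eta$.
\end{lemma}

\begin{proof}
Choose $0<s<\eta/2$ with $\|w-u_p\|+|G_p(w)-v_p|+2s<s_p$. There is $x\in B_p$ such that $f'(x,w)$ exists and $|f'(x,w)-P_p(x)-G_p(w)|<s/4$. Put
$$
x_q=x,\quad u_q=w,\quad a_q=f'(x,w),\quad c_q=P_p(x)+s/4,\quad s_q=s.
$$
Choose $r_q\le r_p$ with $I_q(x)\le s/4$, and then $\rho_q\le s$ with $\overline{B_q}\subseteq B_p$ and $2\rho_q/r_q\le s/4$. We have $|v_q-G_p(w)|<s/2$, and \eqref{nest} follows.

Let $x'\in B_q$. Write $I_p(x')=\max(J_1,J_2)$, where $J_1$ is the supremum over $r_q<|\tau|\le r_p$ and $J_2$ is the supremum over $0<|\tau|\le r_q$. Since $J_1\le I_p(x)+s/4$, we have
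$$
c_p+\Phi(J_1-s_p)\le c_q\le P_q(x').
$$
By \eqref{nest},
$$
J_2\le I_q(x')+\|u_q-u_p\|+|a_q-a_p|\le I_q(x')+s_p-s_q+c_q-c_p,
$$
so also $c_p+\Phi(J_2-s_p)\le P_q(x')$. Thus $P_p\le P_q$ on $B_q$.

Finally, \eqref{low0} gives $v_q-s/4\le G_q(w)\le G_p(w)<v_q+s/2$. So $u_q\in W_q$ and $q$ is a cell.
\end{proof}

For a sequence of cells $p_n$ we replace the subscript $p_n$ by $n$. If $p_1\succ p_2\succ\dots$ and $s_n\to0$, then $(x_n,u_n,v_n)$ converges to some $(x,u,v)$, where $x\in\bigcap_nB_n$ and
\begin{equation}\label{lim}
\|u-u_n\|+|v-v_n|\le s_n .
\end{equation}
The functions $G_n$ decrease to a convex $1$-Lipschitz function $G$, and $G(u)=v$ because $|G_n(u_n)-v_n|<s_n$.

\begin{lemma}\label{limit}
In this situation, suppose that $G$ has a G\^ateaux derivative $\varphi$ at $u$. Then $f$ has the G\^ateaux derivative $\varphi$ at $x$, and $\varphi(u)\ge v$.
\end{lemma}

\begin{proof}
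The numbers $c_n=a_n-v_n$ are bounded and nondecreasing. So $c_n\to c\ge0$ and $a_n\to a=v+c$. For $m>n$ we have $P_n(x_m)\le c_m$, hence $P_n(x)\le c$ by lower semicontinuity. Therefore
$$
I_n(x)\le s_n+\sqrt{K(c-c_n)}\to0 .
$$
It follows that $I(x;u,a,r_n)\to0$, so $f'(x,u)=a\ge v$.

Suppose that for some $y\in B_X$ the number
$$
\theta_y=\limsup_{t\to0+}\Big|\frac{f(x+ty)-f(x)}t-\varphi(y)\Big|
$$
is positive. For $0<\delta<1$, apply \eqref{low} to $p_n$ with $z=\delta y$ and $\beta=\delta\varphi(y)$, and let $n\to\infty$. We get
$$
\max_{\iota=\pm1}\big(G(u+\iota\delta y)-\iota\delta\varphi(y)\big)\ge G(u)+\delta\theta_y/8-4\delta^2 .
$$
This is impossible for small $\delta$, as the left side is $G(u)+o(\delta)$.
\end{proof}

\subsection{Proof of Theorem \ref{th:lip}}

Let $p_0=(x_0,0,0,0,1,1,\min(\eps_0,1))$. This is a cell with $P_0\equiv0$ and $G_0(0)=0$, so $w_0\in W_0$. Also $G_0(w_0)\ge f'(x_0,w_0)$, by \eqref{mv1} with $z=0$ and $\beta\to0+$. Lemma \ref{ref} gives a cell $p_1\prec p_0$ with $u_1=w_0$ and $v_1-s_1>f'(x_0,w_0)-\eps_0$.

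Call a finite or infinite sequence $p_1\succ p_2\succ\dots$, starting with this $p_1$, {\it admissible} if for each of its steps there is $\delta_k\in(0,1]$ such that
$$
u_{k+1}+\delta_kB_X\subseteq W_k,\qquad \eps_k:=s_{k+1}+|v_{k+1}-G_k(u_{k+1})|<\delta_k/k .
$$
By Lemma \ref{ref}, a finite admissible sequence $(p_1,\dots,p_k)$ can be continued with any prescribed $u_{k+1}\in W_k$ and with $\eps_k$ as small as we wish.

For an infinite admissible sequence $b$, let $G^b$ and $u^b$ be the limits described before Lemma \ref{limit}. Let $\varphi$ belong to the subdifferential $\partial G^b(u^b)$. Then $\|\varphi\|\le1$, and $G_k\ge G^b$ together with \eqref{lim} gives
\begin{equation}\label{sub}
G_k(w)\ge G_k(u_{k+1})+\varphi(w-u_{k+1})-\eps_k\qquad(w\in X,\ k\ge1).
\end{equation}

Let $T$ be the set of finite admissible sequences, where $s<t$ means that $s$ properly extends $t$. Let $C_t$ be the closed convex hull of the union of the sets $\partial G^b(u^b)$, over all infinite admissible $b$ extending $t$. Condition (S1) is clear.

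To check (S2), fix $t\in T$, $y\in B_X$ and $\eps>0$. Take $b=(p_n)$ extending $t$ and $\varphi\in\partial G^b(u^b)$ with $\varphi(y)>\sigma_t(y)-\eps$. Let $k$ exceed both $1/\eps$ and the length of $t$, and put $w=u_{k+1}+\delta_ky\in W_k$. Continue $(p_1,\dots,p_k)$ admissibly by a cell $q$ with $u_q=w$ and $s_q+|v_q-G_k(w)|<\eps\delta_k$, and call the resulting sequence $s$.

If $b'$ extends $s$ and $\psi\in\partial G^{b'}(u^{b'})$, then \eqref{sub}, used for $b$ and for $b'$, yields
$$
G_k(w)\ge G_k(u_{k+1})+\delta_k\varphi(y)-\eps\delta_k,\qquad
G_k(u_{k+1})\ge G_k(w)-\delta_k\psi(y)-\eps\delta_k .
$$
Adding these, we get $\psi(y)\ge\varphi(y)-2\eps$. Hence $y>\sigma_t(y)-3\eps$ on $C_s$, and $T$ is a system.

By property (S), some branch of $T$ has a one-point kernel. The branch determines an infinite admissible sequence $b$, and its kernel contains $\partial G^b(u^b)$. So $G^b$ has a G\^ateaux derivative $\varphi$ at $u^b$. By Lemma \ref{limit}, $\varphi$ is the G\^ateaux derivative of $f$ at a point of $B_0$. By the same lemma and \eqref{lim}, $\varphi(w_0)\ge v_1-s_1>f'(x_0,w_0)-\eps_0$. \qed

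\section{Proof of Theorem \ref{main}}

We shall prove the following.

\begin{theorem}\label{th:S}
Every closed subspace of a weak Asplund space has property {\rm (S)}.
\end{theorem}

Together with Theorem \ref{th:lip}, this gives Theorem \ref{main}. Indeed, near any point of $U$, the function $f$ agrees with a positive multiple of a $1$-Lipschitz function on $X$. Taking $w_0=0$, we see that $D$ is dense. Given a segment $[y_0,y_1]\subseteq U$, the function $f$ is absolutely continuous on it, so the segment contains a point $x_0$ with $f'(x_0,y_1-y_0)\ge f(y_1)-f(y_0)$. It remains to apply Theorem \ref{th:lip} near $x_0$, with $w_0$ a small positive multiple of $y_1-y_0$.

The plan of the proof of Theorem \ref{th:S} is as follows. We take a counterexample $T$ of minimal cardinality. Minimality provides large, almost biorthogonal families in $X^*\times X$, and we use them to label the moves down $T$. The labels allow us to define a convex function on $X$ whose subdifferential, at some point of any given dense $G_\delta$-set, contains a translate of the kernel of a branch.

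\subsection{A minimal counterexample}

Property (S) passes from a space $X$ to its closed subspaces $X_0$. To see this, let $(C_t)_{t\in T}$ be a system in $X_0^*$. Consider the pairs $(t,C)$, where $C$ is a minimal compact convex subset of $B_{X^*}$ which the restriction map sends onto $C_t$. Put $(s,C')<(t,C)$ if $s<t$ and $C'\subseteq C$.

Given $(t,C)$, $x\in X$ and $\eps>0$, minimality shows that the image of $\{\varphi\in C:\varphi(x)\le\sigma_C(x)-\eps\}$ is a proper compact convex subset of $C_t$. By the separation theorem and (S2), this image misses some $C_s$ with $s<t$. The preimage of $C_s$ in $C$ contains a minimal set $C'$. So the pairs form a system in $X^*$. By compactness, the kernel of a branch of pairs is mapped onto the kernel of the corresponding branch of $T$. Hence $X_0$ has (S) if $X$ does.

From now on we assume that $X$ is a weak Asplund space without property (S). Let $\kappa$ be the least infinite cardinal for which there is a system in $X^*$ of cardinality at most $\kappa$ with no one-point kernel. We fix such a system $T$.

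By (S2), the oscillation of any given vector on $C_s$ is arbitrarily small for suitable $s<t$. Hence $X$ is not separable. Nor is $X$ an Asplund space, since otherwise each $C_t$ would have slices of arbitrarily small norm diameter, cf. \cite{Ph}. So $X$ has a closed separable subspace $Y$ with nonseparable dual.

Call $\varphi$ a {\it centre} of $t$ if there are $t_k<t$ such that $\sup_{\psi\in C_{t_k}}|\psi(x)-\varphi(x)|\to0$ for every $x\in X$. We say that the sequence $(t_k)$ {\it witnesses} this.

If $\sigma_t$ has a G\^ateaux derivative $\varphi$ at $x$, then $\varphi$ is the only point of $C_t$ at which $x$ attains its maximum. By (S2) and compactness, $\varphi$ is then a centre of $t$. Such points $x$ are dense, so in any system in $X^*$,
\begin{equation}\label{centre}
\sigma_t(x)=\sup\{\varphi(x):\varphi\text{ is a centre of }t\}\qquad(x\in X).
\end{equation}

\subsection{The constructions of Stegall and of Josefson and Nissenzweig}

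For a finite binary word $e$, let $[e]\subseteq2^\omega$ be the set of its extensions. Stegall \cite{St} proved the following: {\it if $Y$ is separable and $Y^*$ is not, then there are a compact set $\Delta\subseteq B_{Y^*}$, a continuous surjection $q:\Delta\to2^\omega$ and vectors $y_e\in Y$ with $\|y_e\|\le2$, such that $|\varphi(y_e)-\mathbf 1_{[e]}(q(\varphi))|\le1/4$ for all $e$ and all $\varphi\in\Delta$}.

Let $P$ be a minimal compact subset of $\{\varphi\in B_{X^*}:\varphi|_Y\in\Delta\}$ which the map $\varphi\mapsto q(\varphi|_Y)$ sends onto $2^\omega$. We code a finite or infinite sequence $\mu=(m_1,m_2,\dots)$ of nonnegative integers by the binary word $0^{m_1}10^{m_2}1\dots$. Let $P_\mu$ be the nonempty compact set of those $\varphi\in P$ whose image extends this word. For finite $\mu$, the set $P_\mu$ is clopen in $P$, and there is $u_\mu\in Y$ with
\begin{equation}\label{bump}
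\|u_\mu\|\le2,\qquad u_\mu\ge3/4\text{ on }P_\mu,\qquad u_\mu\le1/4\text{ on }P\setminus P_\mu .
\end{equation}
By the minimality of $P$,
\begin{equation}\label{irr}
\text{each nonempty open subset of }P_\mu\text{ contains }P_{\mu'}\text{ for some finite }\mu'\supseteq\mu .
\end{equation}

A {\it block} is a family $\mathcal B=\{(\chi_a,z_a)\}$ in $2B_{X^*}\times B_X$ such that
$$
(\chi_a-\chi_{a'})(z_a)\ge1/4\quad\text{whenever }a\ne a' .
$$
We put $|x|_{\mathcal B}=\sup_a|\chi_a(x)|$. A sequence of blocks $\mathcal B_k$ is {\it null} if $|x|_{\mathcal B_k}\to0$ for every $x\in X$.

The Josefson--Nissenzweig theorem \cite{J}, \cite{N} says that {\it the dual of an infinite-dimensional Banach space contains a weak$^*$ null sequence of norm one functionals}. Applied to $X/Y$, it gives such a sequence $(\chi_j)$ in $Y^\perp$.

For every finite-dimensional $F\subseteq X^*$ we have $\liminf_j\operatorname{dist}(\chi_j,F)\ge1/2$. Indeed, if $\|\chi_j-\varphi_j\|\le d$ along a subsequence and $\varphi_j\to\varphi$ in $F$, then $\|\varphi\|\le d$, so $1\le2d$. Hence, passing to a subsequence, we can choose inductively $z_j\in B_X$ with $\chi_j(z_j)>1/3$, $\chi_i(z_j)=0$ for $i<j$, and $|\chi_i(z_j)|\le1/12$ for $i>j$. Thus $\{(\chi_j,z_j):j<\omega\}$ is a block, and its tails form a null sequence. We fix this block.

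\subsection{Large blocks}

\begin{lemma}\label{blocks}
For every infinite regular cardinal $\nu\le\kappa$ there is a null sequence of blocks of cardinality $\nu$.
\end{lemma}

\begin{proof}
The case $\nu=\omega$ has just been dealt with, so let $\nu$ be uncountable. Let $\delta$ range over the numbers $2,1,\frac12,\frac14,\dots$. Call $t$ {\it $\delta$-rich} if there are $\psi_\alpha\in C_t-C_t$ and $x_\alpha\in B_X$, $\alpha<\nu$, with
$$
\|\psi_\alpha\|\le\delta,\qquad\psi_\alpha(x_\alpha)\ge\delta/2,\qquad|\psi_\beta(x_\alpha)|\le\delta/16\quad(\beta<\alpha).
$$

(A). {\it If $t$ is $\delta$-rich, then there is a block of cardinality $\nu$ whose functionals lie in $\frac2\delta(C_t-C_t)$.}

Call a limit ordinal $\alpha<\nu$ good if the closure of $\{\psi_\gamma:\gamma<\alpha\}$ contains a point $\psi'_\alpha$ agreeing with $\psi_\alpha$ at all $x_\beta$, $\beta<\alpha$. If $\alpha$ is not good, then by compactness there are a finite set $F\subseteq\alpha$ and an open rational box in $\mathbb R^F$ which contains $(\psi_\alpha(x_\beta))_{\beta\in F}$ but no $(\psi_\gamma(x_\beta))_{\beta\in F}$ with $\gamma<\alpha$. Different ordinals $\alpha$ cannot share both $F$ and the box. By Fodor's lemma, the limit ordinals which are not good form a nonstationary set. So there are $\nu$ good ordinals.

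For good $\alpha$ let $\chi^\alpha=(\psi_\alpha-\psi'_\alpha)/\delta$. Then $\|\chi^\alpha\|\le2$ and $\chi^\alpha(x_\alpha)\ge7/16$. Also $\chi^\alpha(x_\beta)=0$ for $\beta<\alpha$, and $|\chi^\alpha(x_\beta)|\le1/8$ for $\beta>\alpha$. So the pairs $(\chi^\alpha,x_\alpha)$ form the required block.

\smallskip
(B). {\it There are $\delta$ and $t$ such that every $s<t$ is $\delta$-rich.}

Suppose not. If $t$ is not $\delta$-rich, then neither is any $s<t$. Hence for each $n$, every element of $T$ has below it an element which is not $\delta$-rich for any $\delta\ge2^{-n}$. Consider the pairs $(t,n)$, where $t$ is such an element, with $(s,m)<(t,n)$ if $s<t$ and $m>n$, and attach to $(t,n)$ the set $C_t$. They form a system with no one-point kernel. Working in this system, we may assume that, for each $\delta$, every branch eventually consists of elements which are not $\delta$-rich.

Fix a witness for each pair $(t,\varphi)$, where $\varphi$ is a centre of $t$. A {\it frame} consists of a nonempty set $S\subseteq T$ and a set $Z$ of such pairs, subject to two conditions: every $t\in S$ occurs in a pair from $Z$, and if $(t,\varphi)\in Z$, then $S$ contains $t$ and all terms of the witness. Any fewer than $\nu$ elements and pairs are contained in a frame of cardinality less than $\nu$.

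Given a frame and $t\in S$, let $K_t\subseteq C_t$ be the closed convex hull of
$$
\{\varphi:(s,\varphi)\in Z\text{ for some }s\text{ with }s=t\text{ or }s<t\}.
$$
Then $(K_t)_{t\in S}$ is a system: (S1) is clear, and (S2) is ensured by the witnesses. If the frame has cardinality less than $\nu$, this system has a branch with a one-point kernel, by the minimality of $\kappa$.

We build an increasing continuous chain of frames $(S_\alpha,Z_\alpha)$, $\alpha<\nu$, of cardinality less than $\nu$. Let $K^\alpha_t$ be the corresponding sets. At stage $\alpha$, take a branch $(t_n)$ in $S_\alpha$ with $\bigcap_nK^\alpha_{t_n}=\{\varphi_\alpha\}$. The set $L=\bigcap_nC_{t_n}$ contains $\varphi_\alpha$ and is not a singleton. So there is an admitted value $\delta_\alpha$ of $\delta$ with
$$
\delta_\alpha/2<\sup_{\psi\in L}\|\psi-\varphi_\alpha\|\le\delta_\alpha .
$$
Choose $x_\alpha\in B_X$ with $\sigma_L(x_\alpha)>\varphi_\alpha(x_\alpha)+\delta_\alpha/2$. By \eqref{centre}, each $t_n$ has a centre $\zeta_n$ with $\zeta_n(x_\alpha)>\varphi_\alpha(x_\alpha)+\delta_\alpha/2$. We put all the pairs $(t_n,\zeta_n)$ into $Z_{\alpha+1}$.

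Let $r_\alpha\in L$ be a cluster point of $(\zeta_n)$, and put $\psi_\alpha=r_\alpha-\varphi_\alpha$. Then $\|\psi_\alpha\|\le\delta_\alpha$ and $\psi_\alpha(x_\alpha)\ge\delta_\alpha/2$. Finally, let $s_\alpha=t_n$, where $n$ is so large that $s_\alpha$ is not $\delta_\alpha$-rich and
\begin{equation}\label{flat}
\osc(x_\alpha,K^\alpha_{s_\alpha})\le\delta_\alpha/16 .
\end{equation}
Notice that $r_\alpha,\varphi_\alpha\in K^\gamma_{s_\alpha}$ for all $\gamma>\alpha$.

For limit $\alpha$, the element $s_\alpha$ belongs to an earlier frame. By Fodor's lemma and the regularity of $\nu$, there is a set of $\nu$ ordinals $\alpha$ on which $(s_\alpha,\delta_\alpha)$ has a constant value $(s,\delta)$. If $\beta<\alpha$ are in this set, then $r_\beta,\varphi_\beta\in K^\alpha_s$, and \eqref{flat} gives $|\psi_\beta(x_\alpha)|\le\delta/16$. So $s$ is $\delta$-rich, a contradiction.

\smallskip
(C). Take $\delta$ and $t$ as in (B), and let $(t_k)$ witness that some $\varphi$ is a centre of $t$. Part (A), applied to $t_k$, gives a block $\mathcal B_k$ with $|x|_{\mathcal B_k}\le\frac2\delta\osc(x,C_{t_k})$. These blocks form a null sequence.
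\end{proof}

\subsection{Labels}

Since $\kappa$ may be singular, we combine blocks on three levels. Put $\theta=1/100$. Fix a nondecreasing sequence $(\nu_\xi)_{\xi<\cf\kappa}$ of infinite regular cardinals $\le\kappa$ such that each $\zeta<\kappa$ is less than some $\nu_\xi$. Let $I=\cf\kappa\times\omega$.

The first level is the block $\{(\chi_j,z_j):j<\omega\}$ from subsection 3.2. For the second, Lemma \ref{blocks} gives a null sequence of blocks
$$
\mathcal A_j=\{(\chi_{ji},z_{ji}):i\in I\},
$$
and passing to a subsequence we may assume that $|z_j|_{\mathcal A_j}\le\theta^4$. For the third, fix for each $\xi$ a null sequence of blocks of cardinality $\nu_\xi$. For $j<\omega$ and $i=(\xi,k)\in I$, let
$$
\mathcal B_{ji}=\{(\chi_{ji\alpha},z_{ji\alpha}):\alpha<\nu_\xi\}
$$
be a term of this sequence, with index at least $k$, such that $|z_j|_{\mathcal B_{ji}}\le\theta^4$ and $|z_{ji}|_{\mathcal B_{ji}}\le\theta^4$.

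A {\it label} is a triple $\lambda=(j,i,\alpha)$ as above, and we write $j(\lambda)=j$. For $0<\eta\le\theta^3/2$ we put
$$
\ell^\eta_\lambda=\chi_j+\eta\chi_{ji}+\eta^2\chi_{ji\alpha},\qquad
v_\lambda=z_j+\theta z_{ji}+\theta^2z_{ji\alpha}.
$$
Then $\|\ell^\eta_\lambda\|\le3$ and $\|v_\lambda\|\le2$.

\begin{lemma}\label{gap}
Let $\lambda=(j,i,\alpha)$ and $\lambda'=(j',i',\alpha')$ be distinct labels, and let $y\in X$. Suppose that none of the numbers
$$
\eta(\|y\|+2),\quad|\chi_j(y)|,\quad|\chi_{j'}(y)|,\quad|y|_{\mathcal A_j},\quad|y|_{\mathcal B_{ji}}
$$
exceeds $\theta^3$. Then $(\ell^\eta_\lambda-\ell^\eta_{\lambda'})(y+v_\lambda)\ge2\theta^3\eta^2$. In particular, this holds for $y=0$.
\end{lemma}

\begin{proof}
Let $k\in\{1,2,3\}$ be the first place at which $\lambda$ and $\lambda'$ differ, and let $d$ be the difference of their functionals of level $k$. These two functionals come from one block, so
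$$
d(v_\lambda)\ge\theta^{k-1}/4-5\theta^k-4\theta^4\ge\theta^2/6,\qquad|d(y)|\le2\theta^3 .
$$
We have $\ell^\eta_\lambda-\ell^\eta_{\lambda'}=\eta^{k-1}(d+d')$ with $\|d'\|\le5\eta$, so $|d'(y+v_\lambda)|\le5\theta^3$. It remains to note that $\theta^2/6-7\theta^3\ge2\theta^3$.
\end{proof}

Fix a free ultrafilter $\mathcal N$ on $\omega$, and uniform ultrafilters $\mathcal W$ on $\cf\kappa$ and $\mathcal U_\xi$ on $\nu_\xi$. We say that {\it almost all} pairs $(j,i)$, $i=(\xi,k)$, have some property if it holds for $\mathcal N$-almost all $j$, for $\mathcal W$-almost all $\xi$, for $\mathcal N$-almost all $k$, the quantifiers being taken in this order. This defines an ultrafilter on $\omega\times I$. Adding ``for $\mathcal U_\xi$-almost all $\alpha$'' at the end, we get an ultrafilter $\mathcal U$ on the set of labels. For any $y\in X$, $m<\omega$ and $\zeta<\kappa$, almost all $(j,i)$ satisfy
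\begin{equation}\label{aa}
j\ge m,\qquad\nu_\xi>\zeta,\qquad|y|_{\mathcal A_j}\le\theta^3,\qquad|y|_{\mathcal B_{ji}}\le\theta^3 .
\end{equation}

Next we fix some constants. Put $c_0=1$ and, for $n\ge1$,
$$
\eta_n=\frac{\theta^3c_{n-1}}{2n},\qquad w_n=\frac{c_{n-1}}{6n},\qquad g_n=\theta^3\eta_n^2w_n,\qquad c_n=\frac{c_{n-1}g_n}{32}.
$$
The numbers $R_n=3\sum_{k>n}w_k$ satisfy
\begin{equation}\label{tail}
R_n\le c_n/(n+1);\qquad\text{thus }R_0\le1\text{ and }R_n\le g_n/32\text{ for }n\ge1 .
\end{equation}
For a finite or infinite sequence of labels $\pi=(\lambda_1,\lambda_2,\dots)$, put $\ell_\pi=\sum_nw_n\ell^{\eta_n}_{\lambda_n}$. Then $\|\ell_\pi\|\le1$.

Let $\Sigma(t)=\lim_{\mathcal U}\sigma_t(v_\lambda)$. Call $t\in T$ {\it $n$-stable} if $\Sigma(s)>\Sigma(t)-g_n/4$ for all $s<t$. The function $\Sigma$ is bounded, so below any element of $T$ there is an $n$-stable one.

We now define inductively which finite sequences of labels are {\it words}, and we assign to each word $\pi$ of length $n-1$ an $n$-stable element $p(\pi)\in T$. We write $C_\pi$ and $\sigma_\pi$ for $C_{p(\pi)}$ and $\sigma_{p(\pi)}$. The empty sequence is a word, and $p(\emptyset)$ is any $1$-stable element. For a word $\pi$ of length $n-1$, the words $\pi\lambda$ and the elements $p(\pi\lambda)<p(\pi)$ will satisfy:
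\begin{itemize}
\item[(L1)] $v_\lambda>\sigma_\pi(v_\lambda)-g_n/4$ on $C_{\pi\lambda}$;
\item[(L2)] $|\chi_{j(\lambda)}(v_{\lambda'})|\le\eta_n$ for every term $\lambda'$ of $\pi$;
\item[(L3)] for every $s<p(\pi)$, almost all $(j,i)$ admit an $\alpha$ such that $\lambda=(j,i,\alpha)$ gives a word $\pi\lambda$ with $p(\pi\lambda)<s$.
\end{itemize}

To achieve this, list the elements below $p(\pi)$ as $s_\zeta$, $\zeta<\kappa$, allowing repetitions. Discard the finitely many $j$ which violate (L2). For each remaining pair $(j,i)$, $i=(\xi,k)$, run through the ordinals $\zeta<\nu_\xi$. If the set
$$
\{\alpha<\nu_\xi:\sigma_{s_\zeta}(v_{(j,i,\alpha)})>\sigma_\pi(v_{(j,i,\alpha)})-g_n/4\}
$$
belongs to $\mathcal U_\xi$, then it has cardinality $\nu_\xi$, and we pick from it an $\alpha$ not used before. For $\lambda=(j,i,\alpha)$ we declare $\pi\lambda$ to be a word. Using (S2), we choose an $(n+1)$-stable $p(\pi\lambda)<s_\zeta$ satisfying (L1).

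Since $p(\pi)$ is $n$-stable, for each $\zeta$ the displayed set belongs to $\mathcal U_\xi$ for almost all $(j,i)$. Together with \eqref{aa}, this gives (L3).

\subsection{The convex function}

An {\it infinite word} is a sequence $b$ of labels all of whose finite initial segments are words. It determines a branch of $T$. The kernel $C_b=\bigcap_nC_{b|n}$ of this branch has at least two points.

A word $(\lambda_1,\lambda_2,\dots)$ {\it fits} a sequence of nonnegative integers $(m_1,m_2,\dots)$ of the same length if $j(\lambda_n)\ge m_n$ for all $n$. A {\it position} is a pair $(\mu,\pi)$, where $\pi$ is a finite word which fits $\mu$. By (S2) and (L3), positions have the following extension property.
\begin{itemize}
\item[(E)] If $(\mu,\pi)$ is a position, $m$ is an infinite extension of $\mu$, $x\in X$ and $\eps>0$, then $\pi$ extends to an infinite word $b$ which fits $m$ and satisfies $x>\sigma_\pi(x)-\eps$ on $C_b$.
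\end{itemize}

Consider the functionals
\begin{equation}\label{fun}
100\varphi+r+\ell_b,\qquad\text{where }b\text{ is an infinite word fitting }m,\ \varphi\in P_m,\ r\in C_b .
\end{equation}
Their norms are at most $102$. Let $H$ be their pointwise supremum, a continuous convex function on $X$. For a finite sequence $\mu$ and a finite word $\pi$, let $H_{\mu,\pi}$ be the supremum of those functionals \eqref{fun} for which $m\supseteq\mu$ and $b\supseteq\pi$. Put
$$
f_\pi=\sigma_\pi+\ell_\pi .
$$
This function is $2$-Lipschitz. If $(\mu,\pi)$ is a position of length $n$, then \eqref{irr} and (E) give
\begin{equation}\label{app}
\big|H_{\mu,\pi}(x)-100\sigma_{P_\mu}(x)-f_\pi(x)\big|\le R_n\|x\|\qquad(x\in X).
\end{equation}

\begin{lemma}\label{lock}
Let $(\mu,\pi)$ be a position, let $0<\rho\le1$, and suppose that $H=H_{\mu,\pi}$ on $B(x,4\rho)$. Then there are a position $(\mu^*,\pi^*)$ properly extending $(\mu,\pi)$ and a nonempty open set $V\subseteq B(x,4\rho)$ such that $H=H_{\mu^*,\pi^*}$ on $V$ and $\osc(y,C_{\pi^*})\le17\rho$ for all $y\in V$.
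\end{lemma}

\begin{proof}
Let $n_0$ be the length of $\pi$. For $n>n_0$ put $\rho_n=\rho c_{n-1}/(64c_{n_0})$. Then
\begin{equation}\label{rho}
\rho_n\ge\rho c_{n-1}/64,\qquad\rho_{n+1}=\rho_ng_n/32,\qquad\sum_{n>n_0}\rho_n\le\rho/32 .
\end{equation}

(A). {\it The choice of $\mu^*$.} Take $k>n_0$ with $R_k\|x\|<\rho/4$, and a position $(\mu',\pi')$ of length $k$, extending $(\mu,\pi)$, with $H_{\mu',\pi'}(x)>H(x)-\rho/4$. By \eqref{irr}, there is $\mu''\supseteq\mu'$ such that $100x>100\sigma_{P_{\mu'}}(x)-\rho/4$ on $P_{\mu''}$.

Fix $N$ larger than both the length of $\mu''$ and $1000(\|x\|+4)/\rho$. Extend $\mu''$ to a sequence $\mu^*$ of length $N$ whose last term $m_N$ is so large that
\begin{equation}\label{timer}
|\chi_j(x)|\le\theta^3\rho_N/2\quad\text{for all }j\ge m_N .
\end{equation}
By \eqref{app} and (E), some functional \eqref{fun} with $m\supseteq\mu^*$ and $b\supseteq\pi'$ takes at $x$ a value greater than $H(x)-2\rho$.

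Put $x_{n_0}=x+\rho u_{\mu^*}$. By \eqref{bump}, the value of this functional at $x_{n_0}$ exceeds $H(x)+69\rho$. On the other hand, every functional \eqref{fun} for which $m$ does not extend $\mu^*$ takes at $x_{n_0}$ a value at most $H(x)+29\rho$. Hence
\begin{equation}\label{first}
H=H_{\mu^*,\pi}\quad\text{on }B(x_{n_0},\rho/8).
\end{equation}

(B). {\it The choice of $\pi^*$.} Let $\mathcal F$ be the set of words of length $N$ which extend $\pi$ and fit $\mu^*$. Starting with $\pi_{n_0}=\pi$, we choose, for $n_0<n\le N$, words $\pi_n=\pi_{n-1}\lambda_n$ which are initial segments of members of $\mathcal F$. We put $x_n=x_{n-1}+\rho_nv_{\lambda_n}$ and $F_n=\sup\{f_a:a\in\mathcal F,\ a\supseteq\pi_n\}$. We require that
\begin{equation}\label{win}
F_n(x_n)\ge f_{a'}(x_n)+\rho_ng_n\quad\text{whenever }a'\in\mathcal F\text{ extends }\pi_{n-1}\text{ but not }\pi_n .
\end{equation}
By \eqref{rho}, all the points $x_n$ will lie within $\rho/16$ of $x_{n_0}$.

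Let first $n<N$. Pick $a\in\mathcal F$ extending $\pi_{n-1}$ with $f_a(x_{n-1})>F_{n-1}(x_{n-1})-\rho_ng_n/4$. Let $\lambda_n$ be the $n$-th term of $a$, and let $v=v_{\lambda_n}$. For $a'$ as in \eqref{win}, condition (L1) gives
$$
\sigma_a(x_n)-\sigma_a(x_{n-1})\ge\rho_n\big(\sigma_{\pi_{n-1}}(v)-g_n/4\big),\qquad
\sigma_{a'}(x_n)-\sigma_{a'}(x_{n-1})\le\rho_n\sigma_{\pi_{n-1}}(v).
$$
Lemma \ref{gap} with $y=0$, together with \eqref{tail}, gives
$$
(\ell_a-\ell_{a'})(v)\ge2g_n-4R_n\ge15g_n/8 .
$$
So $f_a(x_n)-f_{a'}(x_n)\ge\rho_ng_n(15/8-1/4-1/4)$, and \eqref{win} holds.

Now let $n=N$, and put $y=x_{N-1}/\rho_N$. By \eqref{rho} and the choice of $N$, we have $\eta_N(\|y\|+2)\le\theta^3$. Suppose that $\pi_{N-1}\lambda\in\mathcal F$ and $j=j(\lambda)$. Then $j\ge m_N$, and $\chi_j$ vanishes at $u_{\mu^*}\in Y$. So \eqref{timer}, (L2) and \eqref{rho} yield
$$
|\chi_j(y)|\le\frac{\theta^3}2+\frac{\eta_N\rho}{32\rho_N}\le\frac{\theta^3}2+\frac{\theta^3}N\le\theta^3 .
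$$
By (S2), (L3) and \eqref{aa}, there is a label $\lambda_N=(j,i,\alpha)$ such that $\pi_N=\pi_{N-1}\lambda_N$ belongs to $\mathcal F$, $|y|_{\mathcal A_j}\le\theta^3$, $|y|_{\mathcal B_{ji}}\le\theta^3$, and
\begin{equation}\label{thin}
x_{N-1}>\sigma_{\pi_{N-1}}(x_{N-1})-\rho_Ng_N/4\quad\text{on }C_{\pi_N}.
\end{equation}
Let $a'$ be as in \eqref{win}. By \eqref{thin} and (L1), $\sigma_{\pi_N}(x_N)\ge\sigma_{a'}(x_N)-\rho_Ng_N/2$. Since $x_N=\rho_N(y+v_{\lambda_N})$, Lemma \ref{gap} gives $(\ell_{\pi_N}-\ell_{a'})(x_N)\ge2\rho_Ng_N$. Thus \eqref{win} holds for $n=N$ as well. We put $\pi^*=\pi_N$.

(C). {\it The set $V$.} We have $\|x_N-x_n\|\le4\rho_{n+1}$, and the functions in \eqref{win} are $2$-Lipschitz. So \eqref{win} remains true at $x_N$ with the margin $\rho_ng_n-16\rho_{n+1}=16\rho_{n+1}$. It follows that $F_{n-1}(x_N)=F_n(x_N)$ for $n_0<n\le N$, and therefore
$$
f_{\pi^*}(x_N)\ge f_{a'}(x_N)+16\rho_{N+1}\quad\text{for all }a'\in\mathcal F\setminus\{\pi^*\}.
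$$
By \eqref{tail}, \eqref{rho} and the choice of $N$, we have $2R_N\|x_N\|<16\rho_{N+1}$. Hence \eqref{app} shows that
$$
H_{\mu^*,\pi^*}>\sup\{H_{\mu^*,a'}:a'\in\mathcal F\setminus\{\pi^*\}\}
$$
at $x_N$. Both sides being Lipschitz, this holds on an open neighbourhood $V\subseteq B(x_{n_0},\rho/8)$ of $x_N$. By \eqref{first}, $H=H_{\mu^*,\pi^*}$ on $V$.

Finally, $\osc(x_{N-1},C_{\pi^*})\le\rho$ by \eqref{thin}, and all points of $V$ lie within $8\rho$ of $x_{N-1}$. This gives the bound on the oscillation.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:S}}

Since $X$ is weak Asplund, there are dense open sets $O_k\subseteq X$ such that $H$ is G\^ateaux differentiable at every point of $\bigcap_kO_k$.

Start with the empty position and $V_0=X$. Suppose that $H=H_{\mu_{k-1},\pi_{k-1}}$ on a nonempty open set $V_{k-1}$. Take a ball of radius at most $1/k$ whose closure lies in $V_{k-1}\cap O_k$, and apply Lemma \ref{lock} to it. This gives a position $(\mu_k,\pi_k)$ and an open set $V_k$.

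The sets $V_k$ have a common point $x\in\bigcap_kO_k$. The infinite word $b=\bigcup_k\pi_k$ fits $m=\bigcup_k\mu_k$. For all $k$ we have $H(x)=H_{\mu_k,\pi_k}(x)$, and $\osc(x,C_{\pi_k})\to0$.

Let $\varphi\in P_m=\bigcap_kP_{\mu_k}$ be a point at which $x$ attains its maximum on $P_m$. By compactness, $\sigma_{P_{\mu_k}}(x)\to\varphi(x)$. Passing to the limit in \eqref{app}, we obtain
$$
H(x)=(100\varphi+r+\ell_b)(x)\quad\text{for every }r\in C_b .
$$
All these functionals are of the form \eqref{fun}, so they belong to $\partial H(x)$. As $C_b$ has at least two points, $H$ is not G\^ateaux differentiable at $x$. This contradiction completes the proof. \qed

\section{A consequence concerning weakly Stegall spaces}

An usco is an upper semicontinuous set-valued map with nonempty compact values. If $F$ is a minimal usco, $U$ and $W$ are open, and $F(U)$ meets $W$, then $F(U')\subseteq W$ for some nonempty open $U'\subseteq U$, cf. \cite{F}.

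A space is weakly Stegall if every minimal usco from a nonempty complete metric space into it is single-valued at some point, cf. \cite{K1}, \cite{MS1}. Stegall's class is defined in the same way, with arbitrary Baire spaces as domains. By \cite{K2}, it is consistent that the dual of a weak Asplund space lies outside Stegall's class. The weaker property, however, always holds.

\begin{proposition}
If $X$ is a closed subspace of a weak Asplund space, then every minimal usco $F$ from a complete metric space into $X^*$ is single-valued at the points of a dense set. In particular, $X^*$ is weakly Stegall.
\end{proposition}

\begin{proof}
Fix a nonempty open subset of the domain. The closed sets $\{z:F(z)\cap nB_{X^*}\ne\emptyset\}$ cover the domain, so one of them contains a nonempty open subset $V$ of the given set. By minimality, $F(V)\subseteq nB_{X^*}$, and we may assume that $n=1$.

Let $T$ consist of the nonempty open subsets of $V$ of diameter at most $1$. Put $U'<U$ if $\overline{U'}\subseteq U$ and $\operatorname{diam}U'\le\frac12\operatorname{diam}U$. Let $C_U$ be the closed convex hull of $F(U)$. By the minimality of $F$, this is a system. Theorem \ref{th:S} gives a branch $(U_n)$ with a one-point kernel. The sets $U_n$ have a common point $z$, and $F(z)$ is contained in this kernel.
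\end{proof}

\section{Comments}

\subsection{The size of the set $D$}
In Theorem \ref{main}, ``dense'' cannot be replaced by ``residual'', even for $X=\mathbb R$. Indeed, every null subset of the line, in particular a dense $G_\delta$-set of measure zero, consists of points of non-differentiability of some Lipschitz function.

\subsection{The Clarke subdifferential}
By Theorem \ref{main}, applied on small balls, the Clarke directional derivative of $f$ at $x$ in a direction $y$ is the upper limit of $f'(z)(y)$ as $z\to x$, $z\in D$. Hence the Clarke subdifferential of $f$ at $x$ is
$$
\bigcap_{\delta>0}\overline{\operatorname{conv}}\,\{f'(z):z\in D\cap B(x,\delta)\}.
$$

\subsection{Concerning Theorem \ref{th:S}}
Dense differentiability of convex functions is enough for \eqref{centre}, but subsection 3.6 uses a dense $G_\delta$-set. Moors and Somasundaram \cite{MS2} showed that dense differentiability of all continuous convex functions does not imply the weak Asplund property, and our proof does not cover all spaces with this weaker property. Nor do we decide the question of Larman and Phelps \cite{LP} whether closed subspaces of weak Asplund spaces are weak Asplund.

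\subsection{Concerning Lemma \ref{blocks}}
The device in part (A), subtracting a limit of earlier functionals which agrees with the given one on the earlier vectors, is known from constructions of biorthogonal systems in spaces $C(K)$, cf. \cite{T}, \cite{DJ}. Part (B) supplies a separation constant which does not depend on $\nu$. This uniformity is what allows us to handle singular $\kappa$.

\end{document}
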